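\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Diffmu}{\mathcal{D}_{\mu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathfrak{X}}
\DeclareMathOperator{\sgrad}{sgrad}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{Generic conjugate points on the area-preserving diffeomorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that conjugate points are typical along 2D Euler flows. On every compact surface and for every $T>0$, the smooth initial velocities whose geodesic has a conjugate point before time $T$ contain a set which is open in $L^2$ and dense in $C^1\cap H^2$. This statement is false in $C^{1,\alpha}$ and in $H^s$ for $s>2$. As a consequence the principle of least action breaks down for Yudovich solutions: for a residual set of initial velocities with continuous vorticity, the flow fails to minimize length on every time interval, however short. The main tool is a perturbation theorem which prescribes the deformation history of a fluid particle. On the round sphere we also show that every flow with nonzero angular momentum has a conjugate point, and we give the sharp bound on its time.
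\end{abstract}

\tableofcontents

\section{Introduction}\label{introsection}

Let $M$ be a compact connected oriented surface, with or without boundary, carrying a smooth metric $ds^2$ with area form $\mu$. Let $\X$ denote the smooth divergence-free vector fields tangent to $\partial M$. Each $U_0\in\X$ generates a global solution of the Euler equation
\begin{equation}\label{euler}
\partial_t U+\nabla_UU=-\nabla P,\qquad \diver U=0,\qquad U(0)=U_0,
\end{equation}
and the flow $\eta(t)$ of $U$ is a geodesic of the $L^2$ metric on the group $\Diffmu(M)$ of area-preserving diffeomorphisms. Arnold~\cite{arnold} asked in 1966 whether these geodesics have conjugate points. Beyond such a point the fluid could have reached the same configuration by a shorter path, so the question is how long an ideal fluid obeys the principle of \emph{least} action.

Misio{\l}ek found the first examples, on the round sphere~\cite{mis93} and on the flat torus~\cite{mis96}. His method has since been applied to ellipsoids~\cite{ty}, to Rossby-Haurwitz waves and spherical harmonics~\cite{benn,suri}, and to Kolmogorov flows~\cite{dmsy,lp}. Preston~\cite{preston} gave a stronger criterion in a rotational cell of a steady flow, and used it to produce many examples on curved surfaces. All of these results start from a flow that is steady, or steady in a rotating frame, and they use detailed knowledge of its streamlines. They do not say whether an arbitrary surface has conjugate points, nor whether a typical flow does. For left-invariant metrics on compact semisimple Lie groups every geodesic has one~\cite{llp}, but the proof needs a bounded adjoint action, which a fluid does not have.

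We will work with the index form. Let $\omega=\curl U$ be the vorticity, and let $g$ be a smooth function with compact support in $(0,T)\times \operatorname{int}M$. The index form of the variation field $\sgrad g$ is
\begin{equation}\label{index}
I_U(g)=\int_0^T\!\!\int_M |\nabla h|^2+\omega\,\{g,h\}\;d\mu\,dt,\qquad h=\partial_tg+U(g);
\end{equation}
see \cite[Section 2]{preston}. If it is negative, there is a conjugate point before time $T$. Perturbations of the initial velocity will be measured in the norm
$$\|V\|_*=\|V\|_{C^1}+\|V\|_{H^2}.$$
Our main result is as follows.

\begin{theorem}\label{mainthm}
Let $T>0$ and $n\in\mathbb N$, and let $O$ be a nonempty open subset of the interior of $M$. Consider the set of $U_0\in\X$ for which $I_U$ is negative definite on some $n$-dimensional subspace of $C_c^\infty((0,T)\times O)$. This set is open in $\X$ for the $L^2$ norm and dense in $\X$ for the norm $\|\cdot\|_*$.

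Each of the corresponding geodesics has a conjugate point at some time $\tau\in(0,T)$. If $M$ is closed, it has at least $n$ of them, counted with multiplicity.
\end{theorem}

The norm $\|\cdot\|_*$ lies exactly at the edge of the Ebin-Marsden theory~\cite{em}, and one cannot go further in either the H\"older or the Sobolev scale. Indeed, on a bounded subset of $C^{1,\alpha}$ with $\alpha>0$, or of $H^s$ with $s>2$, the hypothesis of the following elementary estimate holds for a uniform $T>0$.

\begin{proposition}\label{lowerprop}
If $U_0\in\X$ and $T\|\omega(0)\|_{L^\infty}\exp\int_0^T\|\nabla U\|_{L^\infty}\,dt<1$, then there is no conjugate point in $(0,T]$.
\end{proposition}

Theorem \ref{mainthm} has a consequence for weak solutions. Drivas et al.~\cite{dmsy} point to the need for a geometric theory of Yudovich's solutions with bounded vorticity, and Preston~\cite{preston} suggests that the index form may still make sense for them. The first thing to ask of such a theory is that short pieces of a solution be shortest paths. Brenier~\cite{brenier} proved this in convex domains when the Hessian of the pressure is bounded above; see \cite{dhm} for the torus. We show that it is false for typical Yudovich solutions.

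Let $\mathcal Y$ be the Banach space of divergence-free $L^2$ fields, tangent to $\partial M$, with continuous vorticity. Its norm is $\|U\|_{L^2}+\|\curl U\|_{C^0}$. The Euler equation is globally well-posed in $\mathcal Y$, and the flow consists of area-preserving homeomorphisms.

\begin{theorem}\label{yudthm}
There is a dense $G_\delta$ subset of $\mathcal Y$ whose flows $\eta$ have the following property. For every $t_1<t_2$ and every nonempty open set $O\subset M$, there is a smooth path $\Xi(t)$ in $\Diffmu(M)$, arbitrarily $C^\infty$-close to the identity and equal to it outside $(t_1,t_2)\times O$, such that $\Xi\circ\eta$ is strictly shorter than $\eta$ on $[t_1,t_2]$. The second variation has infinite Morse index on $(t_1,t_2)\times O$.
\end{theorem}

Thus a typical flow with continuous vorticity is nowhere locally minimizing. Variations supported near one trajectory are familiar in three dimensions~\cite{hardest}, where the exponential map is not Fredholm. It is notable that they reappear on surfaces as soon as the vorticity is merely continuous.

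\begin{corollary}\label{injcor}
Suppose $M$ is closed, $s>2$, and $\varepsilon>0$. There are two distinct $H^s$ Euler flows, with initial velocities of norm $\|\cdot\|_*$ less than $\varepsilon$, which bring every particle to the same place at time $1$.
\end{corollary}

Now we describe the mechanism. For an interior point $p$, let $\mathcal H$ be the set of inner products on $T_pM$ having area form $\mu_p$; it is a copy of the hyperbolic plane. The \emph{deformation history} of the particle $p$ is the path
\begin{equation}\label{history}
\gamma^U(t)=\big(\eta(t)^*ds^2\big)_p\in\mathcal H .
\end{equation}
By an \emph{arc} we mean an injective $C^1$ path with nonvanishing derivative. The next theorem says that a $\|\cdot\|_*$-small perturbation can turn one arc into any other, however large. It plays the role that Franks' lemma~\cite{franks} plays in $C^1$ dynamics.

\begin{theorem}\label{franksthm}
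Let $U_0\in\X$, and suppose $\gamma^U\colon[0,T]\to\mathcal H$ is an arc. Let $\gamma\colon[0,T]\to\mathcal H$ be any arc with the same value and derivative at $t=0$, and let $O$ be a neighborhood of $p$. Then there are $V_0^j\in\X$, each equal to $U_0$ near $p$ and outside $O$, such that
$$\|V_0^j-U_0\|_*\to0\qquad\text{and}\qquad \gamma^{V^j}\to\gamma\quad\text{in } C^1([0,T]).$$
\end{theorem}

The reason is that a weak ring of vorticity around $p$ produces a strain which depends \emph{holomorphically} on $\gamma^U(t)$. Polynomials are dense among continuous functions on an arc, so we can give this strain nearly any time dependence we like. Many rings at widely separated scales then add up to a large effect.

We use Theorem \ref{franksthm} to stretch the fluid near $p$ strongly in one direction, then in a second, then in the first and the second again. During each stage one family of shears costs very little energy. The commutator of two such shears is a loop in $\Diffmu(M)$, and a very weak wave of vorticity is enough to make its index negative.

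Several ingredients have a history. The accumulation of strain over many scales underlies the work of Kiselev-\v{S}ver\'ak~\cite{ks} and the ill-posedness theorems in critical spaces~\cite{bl,ej,elmas}, and layers at separated scales are used in~\cite{cmo}. Those constructions make the deformation large, while we need to prescribe its whole history. Holomorphic approximation was used for boundary control of a perfect fluid by Glass-Horsin~\cite{gh}. Waves on a linear background go back to Kelvin; see~\cite{cc}.

We can now answer three natural questions.
\begin{enumerate}
\item Does $\Diffmu(M)$ have conjugate points for every compact surface? \textbf{Yes}, whatever the topology and curvature, along an $L^2$-open set of flows.
\item Constant vorticity on a simply connected surface rules out conjugate points~\cite{preston}. Does nearly constant vorticity at least postpone them? \textbf{No}, by Theorem \ref{mainthm} applied near a flow of constant vorticity.
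\item Are Yudovich solutions locally shortest paths? \textbf{No}, by Theorem \ref{yudthm}.
\end{enumerate}

One may also ask for density in $C^\infty$ when the conjugate time is allowed to be large. We cannot prove this on a general surface. On the round sphere it is true for a simple reason, which is related to the computation in~\cite{llp}.

\begin{theorem}\label{spherethm}
Let $M$ be the round sphere and $U_0\in\X$. Suppose the $L^2$ projection of $U_0$ onto the Killing fields is a rotation with angular speed $\Omega>0$. Then there is a conjugate point at some time $\tau\le2\pi/\Omega$.
\end{theorem}

The hypothesis excludes only a subspace of codimension three. The bound is attained by rigid rotations, whose conjugate times are listed in \cite[Example 1]{preston}.

The paper is organized as follows. Section \ref{backgroundsection} collects the facts we need about the index form and proves Proposition \ref{lowerprop}. In Section \ref{zoomsection} we show that small-scale perturbations obey the Euler equation of a time-dependent flat metric. Section \ref{frankssection} proves Theorem \ref{franksthm}, and Section \ref{wavesection} constructs the negative variation. These are combined in Section \ref{mainsection} to prove Theorems \ref{mainthm} and \ref{yudthm} and Corollary \ref{injcor}. Section \ref{spheresection} treats the sphere.

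\section{Background}\label{backgroundsection}

In coordinates with $\mu=da_1\wedge da_2$, our conventions are $\sgrad f=(-\partial_2f,\partial_1f)$ and $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. The vorticity is defined by $dU^\flat=\omega\mu$, so that $\curl\sgrad f=\Delta f$.

We use the following classical facts; see \cite{yudovich} and \cite[Chapter 17]{taylor}. For $U_0\in\mathcal Y$, equation \eqref{euler} has a unique weak solution with bounded vorticity, defined for all $t\in\R$, and it is smooth if $U_0$ is. The energy is conserved and $\omega(t)\circ\eta(t)=\omega(0)$. The field $U(t)$ is bounded and log-Lipschitz, with constants at most $C\|U_0\|_{\mathcal Y}$. The map $U_0\mapsto U$ is continuous from $\mathcal Y$ to $C([-T,T];L^2)$.

It follows that when initial data converge in $\mathcal Y$, the velocities, the flows and their inverses converge uniformly, and hence so do the vorticities. Thus $U_0\mapsto U(t)$ is a homeomorphism of $\mathcal Y$ for each $t$. By the Hodge decomposition $\X$ is dense in $\mathcal Y$. For two smooth solutions we also have the energy inequality
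\begin{equation}\label{energy}
\|V(t)-U(t)\|_{L^2}\le\|V_0-U_0\|_{L^2}\exp\int_0^t\|\nabla U\|_{L^\infty}\,dt' .
\end{equation}

For $s>2$ the $L^2$ exponential map is smooth on $H^s$~\cite{em}, and $\eta(\tau)$ is \emph{conjugate} to the identity if $d\exp(\tau U_0)$ is not an isomorphism. This operator is Fredholm of index zero~\cite{emp,bmp}, so it is equivalent to say that a nonzero Jacobi field vanishes at $t=0$ and $t=\tau$. If there is no conjugate point in $(0,T]$, the index form is nonnegative on fields vanishing at $0$ and $T$; see \cite{mis96} and \cite[Section 3]{dmsy}. When $M$ is closed, the Morse index on $[0,T]$ equals the number of conjugate points in $(0,T)$ counted with multiplicity~\cite{mp}.

Formula \eqref{index} involves $\nabla U$, so we give a definition that also covers weak solutions. Let $g\in C_c^\infty((t_1,t_2)\times\operatorname{int}M)$ and $Y=\sgrad g$. For each $t$ let $\Xi_s(t)$ be the time-$s$ flow of the autonomous field $Y(t)$. Since $\eta(t)$ preserves area, the action of $\Xi_s\circ\eta$ is
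\begin{equation}\label{action}
E(s)=\frac12\int_{t_1}^{t_2}\!\!\int_M\big|\partial_t\Xi_s+D\Xi_s\,U\big|^2\,d\mu\,dt .
\end{equation}
This is a smooth function of $s$, and we define $I_U(g)=E''(0)$.

\begin{lemma}\label{indexlemma}
Let $U$ be the solution with initial value $U_0\in\mathcal Y$.
\begin{enumerate}
\item[(a)] $I_U$ is a quadratic form in $g$, for which functions with disjoint supports are orthogonal. For fixed $g$, it is continuous with respect to $U\in L^2((t_1,t_2)\times M)$.
\item[(b)] If $I_U(g)<0$, then $\Xi_s\circ\eta$ is strictly shorter than $\eta$ for small $s\ne0$.
\item[(c)] If $U$ is smooth, then $I_U(g)$ is the index form of $Y\circ\eta$ and is given by \eqref{index}.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D_t=\partial_t+\nabla_U$. Differentiating \eqref{action} gives $E'(0)=\iint\langle D_tY,U\rangle$ and
$$E''(0)=\iint |D_tY|^2-\langle R(Y,U)U,Y\rangle+\langle D_t\nabla_YY,U\rangle .$$
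No derivative falls on $U$, and the integrand is a polynomial of degree two in $U$. This proves (a).

The weak form of \eqref{euler} says $E'(0)=0$, so $I_U(g)<0$ implies $E(s)<E(0)$ for small $s\neq0$. The squared length of any path is at most $2(t_2-t_1)$ times its action, with equality for $\eta$ because its speed is constant. This proves (b).

A smooth $\eta$ is a geodesic, so $E''(0)$ is the index form. By \cite[Section 2]{preston}, for any divergence-free $Y$ tangent to $\partial M$ and vanishing at the endpoints, the index form equals
\begin{equation}\label{indexZ}
\iint|Z|^2+\omega\,\mu(Y,Z),\qquad Z=\partial_tY+[U,Y].
\end{equation}
For $Y=\sgrad g$ we have $Z=\sgrad h$, which gives (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lowerprop}]
Let $Y$ vanish at $t=0$ and at $t=\tau\le T$. Since $D_tY=Z+\nabla_YU$, we have
$$\|Y(t)\|_{L^2}\le \exp\Big(\int_0^T\|\nabla U\|_{L^\infty}\Big)\int_0^\tau\|Z\|_{L^2}\,dt .$$
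By Cauchy-Schwarz and the hypothesis, \eqref{indexZ} is positive unless $Z=0$, in which case $Y=0$. A Jacobi field vanishing at $0$ and $\tau$ has index zero, so it is trivial.
\end{proof}

\section{The flow near a single particle}\label{zoomsection}

Fix an interior point $p$ and a chart $a=(a_1,a_2)$ centered at $p$ in which $\mu=da_1\wedge da_2$. Then $\mathcal H$ becomes the set of positive symmetric matrices of determinant one. For $\gamma\in\mathcal H$ and functions of $b\in\R^2$, we write
$$\Delta_\gamma f=\diver(\gamma^{-1}\nabla f),\qquad |\nabla f|^2_\gamma=\gamma^{-1}\nabla f\cdot\nabla f,\qquad K_\gamma\zeta=\sgrad\Big(\frac1{4\pi}\log(\gamma b\cdot b)*\zeta\Big).$$
Thus $K_\gamma$ is the Biot-Savart law of the flat metric $\gamma$.

Given a continuous path $\gamma\colon[0,T]\to\mathcal H$ and $\psi_0\in C_c^\infty(\R^2)$, consider the \emph{model equation}
\begin{equation}\label{model}
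\partial_t\zeta+w\cdot\nabla\zeta=0,\qquad w(t)=K_{\gamma(t)}\zeta(t),\qquad\zeta(0)=\zeta_0:=\Delta_{\gamma(0)}\psi_0 .
\end{equation}
A \emph{solution with data $(\gamma,\psi_0)$} means a compactly supported $\zeta\in C^1([0,T]\times\R^2)$ satisfying \eqref{model}. If $\xi$ is the flow of $w$, then $\zeta=\zeta_0\circ\xi^{-1}$. So the $L^q$ norms of $\zeta$ are conserved, and the usual Schauder bootstrap shows that $\zeta$ is smooth in $b$. Our estimates will apply to every solution, so uniqueness plays no role. The model has the index form
\begin{equation}\label{modelindex}
J(g)=\int_0^T\!\!\int_{\R^2}|\nabla h|^2_{\gamma(t)}+\zeta\{g,h\}\,db\,dt,\qquad h=\partial_tg+w\cdot\nabla g .
\end{equation}

For small $r>0$ define a field on $M$ by
$$W^r[\psi_0]=\sgrad\big(r^2\psi_0(a/r)\big).$$
Its $L^2$ norm is $O(r^2)$. If the chart is orthonormal at $p$, then by scaling
\begin{equation}\label{scaling}
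\limsup_{r\to0}\|W^r[\psi_0]\|_*\le C\big(\|D^2\psi_0\|_{L^\infty}+\|D^3\psi_0\|_{L^2}\big).
\end{equation}

\begin{lemma}\label{zoomlemma}
Let $U_0\in\X$ and $\psi_0\in C_c^\infty(\R^2)$, and let $V^r$ be the Euler solution with initial value $U_0+W^r[\psi_0]$. There is a solution of \eqref{model} with data $(\gamma^U,\psi_0)$ such that the following hold along some sequence $r\to0$.
\begin{enumerate}
\item[(a)] $\gamma^{V^r}\to B^\top\gamma^UB$ in $C^1([0,T])$, where $B(t)=D\xi(t,0)$.
\item[(b)] For $g\in C_c^\infty((0,T)\times\R^2)$, define $g^r$ by $g^r(t,\eta(t,a))=r^2g(t,a/r)$, where $\eta$ is the flow of $U$. Then $r^{-4}I_{V^r}(g^r)\to J(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pull everything back by $\eta(t)$. Let $G(t,a)$ be the matrix of $\eta(t)^*ds^2$, so that $\det G=1$ and $G(t,0)=\gamma^U(t)$. The field $\eta(t)^*(V^r-U)$ is divergence-free, and its flow is $\Psi=\eta^{-1}\circ\eta^r$, where $\eta^r$ is the flow of $V^r$. By conservation of vorticity, its curl in the metric $G(t)$ is
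$$\big(\curl V^r(0)\big)\circ\Psi^{-1}-\omega_0,\qquad\text{where }\omega_0=\curl U_0 .$$

Now pass to the variable $b=a/r$, which ranges over a disc of radius comparable to $1/r$. Denote the rescaled field by $w^r$, its flow by $\xi^r(t,b)=r^{-1}\Psi(t,rb)$, and its curl by $\zeta^r$. With $G^r(t,b)=G(t,rb)$ we have
\begin{gather}
\diver w^r=0,\qquad \partial_1(G^rw^r)_2-\partial_2(G^rw^r)_1=\zeta^r,\label{divcurl}\\
\zeta^r(t,b)=\zeta_0^r\big((\xi^r)^{-1}(t,b)\big)+\omega_0\big(r(\xi^r)^{-1}(t,b)\big)-\omega_0(rb).\label{zetar}
\end{gather}
Here $\zeta_0^r=\diver(G^r(0)^{-1}\nabla\psi_0)$ has support in a fixed disc and tends to $\zeta_0$ in $C^1$. The function $\zeta^r$ is uniformly bounded, and \eqref{energy} shows that $\|w^r(t)\|_{L^2}$ is uniformly bounded.

For a local stream function of $w^r$, the system \eqref{divcurl} is a uniformly elliptic equation whose coefficients are bounded in every $C^k$. Interior estimates on unit discs show that $w^r$ is bounded and log-Lipschitz on $|b|\le c/r$, uniformly in $r$ and $t$. Hence $\xi^r$ moves points a bounded distance. Moreover, on each fixed disc, $(\xi^r)^{-1}$ is uniformly H\"older in $(t,b)$ with some exponent $\beta\in(0,1)$. By \eqref{zetar} the same is true of $\zeta^r$. Schauder estimates then bound $w^r(t)$ in $C^{1,\beta}$ on each fixed disc.

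Along a sequence $r\to0$ we therefore have $\zeta^r\to\zeta$ locally uniformly. The last two terms of \eqref{zetar} differ by $O(r)$, so $\zeta$ has compact support. Suppose $t_r\to t$. Any $C^1_{\mathrm{loc}}$ limit of $w^r(t_r)$ lies in $L^2(\R^2)$, is divergence-free, and has curl $\zeta(t)$ in the metric $\gamma^U(t)$. By Liouville's theorem it equals $w(t):=K_{\gamma^U(t)}\zeta(t)$. Thus $w^r\to w$ in $C([0,T];C^1_{\mathrm{loc}})$. It follows that $\xi^r\to\xi$ in $C^1([0,T];C^1_{\mathrm{loc}})$ and that $\zeta=\zeta_0\circ\xi^{-1}$. So $\zeta$ solves \eqref{model}.

Part (a) now follows from the identity
$$\gamma^{V^r}(t)=D\xi^r(t,0)^\top\,G\big(t,r\xi^r(t,0)\big)\,D\xi^r(t,0).$$
For (b), set $h^r=\partial_tg+w^r\cdot\nabla g$. Changing variables in \eqref{index} gives
$$r^{-4}I_{V^r}(g^r)=\iint (G^r)^{-1}\nabla h^r\cdot\nabla h^r+\big(\omega_0(rb)+\zeta^r\big)\{g,h^r\}\,db\,dt .$$
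The limit is $J(g)+\omega_0(p)\iint\{g,h\}$, and the last integral vanishes because $g$ has compact support.
\end{proof}

\section{Proof of Theorem \ref{franksthm}}\label{frankssection}

Choose the chart to be orthonormal at $p$. With $z=b_1+ib_2$, we identify $\mathcal H$ with the unit disc $\mathbb D$ through the Beltrami coefficient $\nu$, defined by
\begin{equation}\label{beltrami}
\gamma b\cdot b=\frac{|z+\nu\bar z|^2}{1-|\nu|^2}.
\end{equation}
Rotating the coordinates multiplies $\nu$ by a constant of modulus one. We write $\nu^V$ for the path corresponding to $\gamma^V$, and set $c=(\nu^U)'(0)\ne0$. Let
$$\mathcal A=\{\nu\in C^1([0,T];\mathbb C):\nu(0)=0,\ \nu'(0)=c\}.$$
This is an affine space over the Banach space $\mathcal A_0$ of paths with $\nu(0)=\nu'(0)=0$. The arcs in $\mathbb D$ form an open subset $\mathcal E\subset\mathcal A$.

Given $\psi_0\in C_c^\infty(\R^2\setminus\{0\})$, put $\zeta_0=\Delta\psi_0$ and
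$$S(\gamma)=D(K_\gamma\zeta_0)(0).$$
This traceless matrix depends smoothly on $\gamma\in\mathcal H$, and it vanishes when $\gamma$ is the identity. For a path $\nu\in\mathcal A$ with values in $\mathbb D$, corresponding to $\gamma$, set $Q(t)=\int_0^tS(\gamma(t'))\,dt'$. Then $Q^\top\gamma+\gamma Q$ is tangent to $\mathcal H$ along $\gamma$. Let $X_{\psi_0}(\nu)\in\mathcal A_0$ be its expression in the coordinate $\nu$. The map $X_{\psi_0}$ is a locally Lipschitz vector field on the open set of $\mathbb D$-valued paths in $\mathcal A$. It describes the effect of one weak ring of vorticity.

\begin{lemma}\label{steplemma}
Fix $\psi_0\in C_c^\infty(\R^2\setminus\{0\})$, and let $\mathcal B\subset\mathcal A$ be a bounded set of paths with values in a compact subset of $\mathbb D$. There are $C,\delta_0>0$ with the following property. If $V_0\in\X$ has $\nu^V\in\mathcal B$ and $0<\delta<\delta_0$, then there are arbitrarily small $r$ for which $\tilde V_0=V_0+\delta W^r[\psi_0]$ satisfies
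$$\big\|\nu^{\tilde V}-\nu^V-\delta X_{\psi_0}(\nu^V)\big\|_{C^1}\le C\delta^2 .$$
\end{lemma}

\begin{proof}
Consider any solution of \eqref{model} with data $(\gamma^V,\delta\psi_0)$, and write its vorticity as $\delta\tilde\zeta$. All constants below depend only on $\psi_0$, $T$ and $\mathcal B$. The conserved $L^1$ and $L^\infty$ norms give $|w|\le C\delta$, so $\tilde\zeta$ is supported in a fixed disc. The kernel of $K_\gamma$ is locally integrable, so $K_\gamma$ is bounded in each $C^k$ on functions with this support.

The transport equation thus gives
$$\|\tilde\zeta(t)\|_{C^2}\le C\exp\Big(C\delta\int_0^t\|\tilde\zeta\|_{C^2}\Big),$$
whence $\|\tilde\zeta\|_{C^2}\le C$ for small $\delta$. Then $\|\partial_t\tilde\zeta\|_{C^1}\le C\delta$, and therefore
$$\|w(t)-\delta K_{\gamma^V(t)}\zeta_0\|_{C^1}\le C\delta^2 .$$
Since $\xi(t,0)=O(\delta)$ and $B'=Dw(t,\xi(t,0))B$, we obtain $B=\mathrm{Id}+\delta Q+O(\delta^2)$ in $C^1([0,T])$. The claim follows from Lemma \ref{zoomlemma}(a), applied to $V_0$ and $\delta\psi_0$.
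\end{proof}

Although the admissible $r$ depend on $V_0$, the constant $C$ does not. This will let us iterate. Next we show that the vector fields $X_{\psi_0}$ point in almost every direction.

\begin{lemma}\label{denselemma}
For each $\nu\in\mathcal E$, the set $\{X_{\psi_0}(\nu):\psi_0\in C_c^\infty(\R^2\setminus\{0\})\}$ is dense in $\mathcal A_0$.
\end{lemma}

\begin{proof}
We first compute $S(\gamma)$. The Green's function of $\Delta_\gamma$ is $\frac1{2\pi}\log|z+\nu\bar z|$ up to a constant. Hence the quadratic Taylor term at the origin of the stream function of $K_\gamma\zeta_0$ is
$$-\frac1{4\pi}\re\big[F(\nu)\,(z+\nu\bar z)^2\big],\qquad\text{where } F(\nu)=\int_{\R^2}\frac{\zeta_0}{(z+\nu\bar z)^2}\,db .$$
The forms $\re[q(z+\nu\bar z)^2]$ with $q\in\mathbb C$ are exactly the $\Delta_\gamma$-harmonic quadratic forms. Their skew-gradients make up the plane
$$\Sigma_\gamma=\{S:\tr S=0,\ \gamma S\text{ is symmetric}\}.$$
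Thus $S(\gamma)=L_\gamma F(\nu)$, for a continuous family of real-linear isomorphisms $L_\gamma\colon\mathbb C\to\Sigma_\gamma$ independent of $\psi_0$.

Write $z=|z|e^{i\theta}$, expand in powers of $\nu$, and integrate by parts. This gives
$$F(\nu)=\sum_{n\ge0}(n+1)(-\nu)^n\big(4-(2n+2)^2\big)\int_{\R^2}\psi_0\,|z|^{-4}e^{-i(2n+2)\theta}\,db .$$
Taking $\psi_0=\phi(|z|)\re(qe^{i(2n+2)\theta})$, we obtain any complex multiple of $\nu^n$ for $n\ge1$. By linearity, $F$ can be any polynomial with $F(0)=0$.

Now take an element of $\mathcal A_0$. It corresponds to a $C^1$ path of symmetric matrices $H(t)$ with $\tr(\gamma^{-1}H)=0$ and $H(0)=H'(0)=0$. Solve the linear equation
$$2\gamma Q'=H'-Q^\top\gamma'-\gamma'Q,\qquad Q(0)=0 .$$
The right side is symmetric, so $\gamma Q'$ is symmetric and $(Q^\top\gamma+\gamma Q)'=H'$. Hence $Q^\top\gamma+\gamma Q=H$, which implies $\tr Q=0$. We conclude that $Q'(t)=L_{\gamma(t)}q(t)$ for a continuous function $q$ with $q(0)=0$.

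Since $\nu$ is injective, $q$ is a continuous function on the Jordan arc $\nu([0,T])$. This compact set has connected complement and empty interior. By Mergelyan's theorem \cite[Theorem 20.5]{rudin}, $q(t)$ is a uniform limit of functions $F(\nu(t))$ with $F$ a polynomial, and we may subtract the constant terms because $q(0)=0$. The corresponding paths $\int_0^tS(\gamma)$ converge to $Q$ in $C^1$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{franksthm}]
Call $V_0\in\X$ \emph{admissible} if it equals $U_0$ near $p$ and outside $O$. In that case $\nu^V\in\mathcal A$, because $(\gamma^V)'(0)$ is the Lie derivative of $ds^2$ along $V_0$ at $p$. Let $\mathcal R$ be the set of $C^1$ limits of paths $\nu^{V^j}$, where the $V_0^j$ are admissible and $\|V_0^j-U_0\|_*\to0$. This is a closed subset of $\mathcal A$ containing $\nu^U$. We must show $\mathcal E\subset\mathcal R$.

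\emph{Step 1: $\mathcal R$ is invariant.} Let $\bar\nu\in\mathcal R\cap\mathcal E$, and let $\nu_s$ be the integral curve of $X=X_{\psi_0}$ starting at $\bar\nu$. We claim $\nu_s\in\mathcal R$ for small $s>0$.

Choose a ball $\mathcal B$ about $\bar\nu$ on which $X$ is Lipschitz and Lemma \ref{steplemma} applies. Start with an admissible $V_0$ for which $\|V_0-U_0\|_*$ and $\|\nu^V-\bar\nu\|_{C^1}$ are less than $\varepsilon$. Apply Lemma \ref{steplemma} $m$ times in succession with $\delta=s/m$. At each step take $r$ so small that the new ring lies in $O$ and is disjoint from the previous ones.

The resulting paths are those of Euler's polygon method for $X$, with local error $O(\delta^2)$. If $s$, $\varepsilon$ and $1/m$ are small, they remain in $\mathcal B$, and the last one is within $C(\varepsilon+s/m)$ of $\nu_s$. By \eqref{scaling} each ring has norm $\|\cdot\|_*$ at most $C\delta$. Their supports are disjoint, so their sum has $C^1$ norm at most $Cs/m$ and $H^2$ norm at most $Cs/\sqrt m$. Letting $\varepsilon\to0$ and $m\to\infty$ proves the claim.

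\emph{Step 2: $\mathcal R\cap\mathcal E$ is open.} Let $\nu^0\in\mathcal R$ be the center of a ball of radius $2\varrho$ contained in $\mathcal E$, and let $\nu^*\in\mathcal A$ satisfy $\|\nu^*-\nu^0\|<\varrho$. All norms here are $C^1$ norms. Apply Ekeland's principle~\cite{ekeland} to the function $d(\nu)=\|\nu-\nu^*\|$ on the complete space $\mathcal R$. It gives $\bar\nu\in\mathcal R$ with $d(\bar\nu)\le d(\nu^0)$ and
\begin{equation}\label{ekeland}
d(\nu)\ge d(\bar\nu)-\tfrac12\|\nu-\bar\nu\|\qquad\text{for all }\nu\in\mathcal R .
\end{equation}
In particular $\bar\nu\in\mathcal E$. Suppose $D=d(\bar\nu)>0$. By Lemma \ref{denselemma}, choose $\psi_0$ with $\|X_{\psi_0}(\bar\nu)-(\nu^*-\bar\nu)\|\le D/4$. The paths $\nu_s\in\mathcal R$ of Step 1 then satisfy
$$d(\nu_s)\le D-\tfrac34sD+o(s),\qquad\|\nu_s-\bar\nu\|\le\tfrac54sD+o(s).$$
This contradicts \eqref{ekeland}. Hence $\nu^*=\bar\nu\in\mathcal R$.

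\emph{Step 3: $\mathcal E$ is connected.} The $\mathbb D$-valued paths in $\mathcal A$ with $\re(\bar c\,\nu')>0$ form a convex subset of $\mathcal E$. Any $\nu\in\mathcal E$ satisfies this inequality on some interval $[0,\varepsilon]$. Put $\sigma(t)=\varepsilon(1-e^{-t/\varepsilon})$. The paths $t\mapsto\nu((1-s)t+s\sigma(t))$, for $0\le s\le1$, join $\nu$ to the convex subset within $\mathcal E$.

Thus $\mathcal R\cap\mathcal E$ is a nonempty open and closed subset of the connected space $\mathcal E$.
\end{proof}

\section{A negative variation for the model equation}\label{wavesection}

Given $\gamma_1,\gamma_2\in\mathcal H$, let $\gamma_*$ be the step path equal to $\gamma_1$ on the first and third quarters of $[0,T]$, and to $\gamma_2$ on the second and fourth.

\begin{proposition}\label{waveprop}
For any $T,\varepsilon>0$ there exist $\gamma_0,\gamma_1,\gamma_2\in\mathcal H$, $\psi_0\in C_c^\infty(\R^2)$, and $g\in C_c^\infty((0,T)\times\R^2)$ with the following properties.
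\begin{enumerate}
\item[(a)] A linear isometry of $\gamma_0$ interchanges $\gamma_1$ and $\gamma_2$.
\item[(b)] Measured in the metric $\gamma_0$, we have $\|D^2\psi_0\|_{L^\infty}+\|D^3\psi_0\|_{L^2}<\varepsilon$.
\item[(c)] Let $\gamma^j$ be continuous paths starting at $\gamma_0$, with values in a common compact subset of $\mathcal H$, which converge almost everywhere to $\gamma_*$. Then for all large $j$, every solution of \eqref{model} with data $(\gamma^j,\psi_0)$ has $J(g)<0$.
\end{enumerate}
\end{proposition}

The proof needs two bounds on the Biot-Savart law for very anisotropic metrics. It is essential that the first one is independent of $\gamma$. Unless stated otherwise, norms in this section are Euclidean in $b$, and $D_R$ is the disc $|b|\le R$.

\begin{lemma}\label{bslemma}
Let $\gamma\in\mathcal H$ have largest eigenvalue $\lambda\ge1$, and let $\rho\in C^1(\R^2)$ have mean zero and support in $D_R$. Then
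$$\|K_\gamma\rho\|_{L^2(D_R)}\le2R\|\rho\|_{L^2},\qquad\|DK_\gamma\rho\|_{L^2}\le\lambda\|\rho\|_{L^2}.$$
\end{lemma}

\begin{proof}
After a rotation, $\Delta_\gamma=\lambda^{-1}\partial_1^2+\lambda\partial_2^2$. Its symbol has modulus at least $\lambda^{-1}|k|^2$, which gives the second bound.

For the first, take the Fourier transform in $b_1$ only. Then $\Delta_\gamma^{-1}$ becomes convolution in $b_2$ with $-e^{-|k_1||b_2|/\lambda}/(2|k_1|)$. The kernels of $\partial_1\Delta_\gamma^{-1}$ and $\partial_2\Delta_\gamma^{-1}$ are thus both bounded by $\frac12$. By Plancherel and Minkowski, for every $b_2$,
$$\|K_\gamma\rho(\cdot,b_2)\|_{L^2(\R)}\le\int_{-R}^R\|\rho(\cdot,b_2')\|_{L^2(\R)}\,db_2'\le\sqrt{2R}\,\|\rho\|_{L^2}.$$
Square this and integrate over $|b_2|\le R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{waveprop}]
Let $N$ be a large parameter. Let $e_1,e_2$ be the standard basis and $e_0=(e_1+e_2)/\sqrt2$. For $i=0,1,2$ define
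$$\gamma_i=N\,e_i\otimes e_i+N^{-1}e_i^\perp\otimes e_i^\perp,\qquad\text{so that}\qquad\Delta_{\gamma_i}=N^{-1}\partial_{e_i}^2+N\partial_{e_i^\perp}^2 .$$
The reflection $b_1\leftrightarrow b_2$ gives (a).

\emph{The variation.} Fix a smooth $\kappa$ supported in $D_{1/2}$ with $\int\kappa^2=1$, and set
$$g=c_1(t)f_1+c_2(t)f_2,\qquad f_i=\kappa(b/N)\sin b_i .$$
Here $c_1,c_2\in C_c^\infty(0,T)$ are fixed so that $(c_1,c_2)$ runs counterclockwise around the unit square, starting from the origin and covering one side in each quarter of $[0,T]$. Thus $c_i'\neq0$ only when $\gamma_*=\gamma_i$, and $\int(c_1c_2'-c_2c_1')\,dt=2$.

In the metric $\gamma_i$ the expensive derivative of $f_i$ falls only on the cutoff. Hence $\int|\nabla f_i|^2_{\gamma_i}\le C(N^{-1}N^2+N\cdot N^{-2}N^2)$, and so
\begin{equation}\label{cost}
\iint|\nabla\partial_tg|^2_{\gamma_*}\le C_0N
\end{equation}
with $C_0$ independent of $N$. Set $\Gamma=4C_0+1$. From now on, constants $C$ and $O(\cdot)$ may depend on $T$ and $\Gamma$, but not on $N$ or $j$.

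\emph{The vorticity.} Fix a smooth $\chi$ supported in $D_1$ and equal to $1$ on $D_{1/2}$. Put
$$\Phi=\chi(b/N)\cos(b_1+b_2),\qquad\psi_0=\Gamma\,\partial_1^2\partial_2^2\Phi .$$
The operator $\partial_{e_0^\perp}$ annihilates $b_1+b_2$, so each application of it gains a factor $N^{-1}$. The derivatives along a $\gamma_0$-orthonormal frame are $N^{-1/2}\partial_{e_0}$ and $N^{1/2}\partial_{e_0^\perp}$, and each of these gains $N^{-1/2}$. Since $\psi_0$ is supported in $D_N$, the two norms in (b) are $O(N^{-1})$ and $O(N^{-1/2})$. So (b) holds for large $N$.

The initial vorticity is
$$\zeta_0=\frac\Gamma N\,\partial_1^2\partial_2^2\Theta,\qquad\Theta=\big(\partial_{e_0}^2+N^2\partial_{e_0^\perp}^2\big)\Phi,$$
and each derivative of $\Theta$ is bounded independently of $N$. Therefore
\begin{equation}\label{zetabounds}
\|\zeta_0\|_{C^1}\le C/N,\qquad\|\zeta_0\|_{L^2}\le C,\qquad\|\zeta_0\|_{L^1}\le CN .
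\end{equation}
The symbols of $-\Delta_{\gamma_1}$ and $-\Delta_{\gamma_2}$ are at least $Nk_2^2$ and $Nk_1^2$ respectively. The factor $\partial_1^2\partial_2^2$ cancels either one, so
\begin{equation}\label{slow}
\|K_{\gamma_i}\zeta_0\|_{H^1}\le CN^{-2}\|\Theta\|_{H^4}\le C/N\qquad\text{for } i=1,2 .
\end{equation}

On the support of $g$ we have $\zeta_0=-2\Gamma N^{-1}\cos(b_1+b_2)$ and
$$\{f_1,f_2\}=\kappa(b/N)^2\cos b_1\cos b_2+O(N^{-1}).$$
The trigonometric polynomial $\cos(b_1+b_2)\cos b_1\cos b_2$ has mean $\frac14$. Hence
\begin{equation}\label{gain}
\iint\zeta_0\{g,\partial_tg\}=2\int\zeta_0\{f_1,f_2\}=-\frac{4\Gamma}N\Big(\frac{N^2}4+O(N)\Big)=-\Gamma N+O(1).
\end{equation}
This beats the cost \eqref{cost}. It remains to show that the motion of the vorticity does not interfere.

\emph{The nonlinear evolution.} Let $\gamma=\gamma^j$, and let $\lambda(t)\geq1$ be its largest eigenvalue. The field $K_\gamma\zeta_0\in H^1$ depends continuously on $\gamma\in\mathcal H$. So for fixed $N$ and all large $j$, dominated convergence together with \eqref{cost} and \eqref{slow} gives
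\begin{equation}\label{close}
\int_0^T\lambda^3\,dt\le2TN^3,\qquad\int_0^T\lambda\,\|K_\gamma\zeta_0\|_{H^1}^2\,dt\le\frac CN,\qquad\iint|\nabla\partial_tg|^2_\gamma\le2C_0N .
\end{equation}

Let $\zeta$ solve \eqref{model}. The length of $w$ in the metric $\gamma(t)$ is at most $C\|\zeta\|_{L^1}^{1/2}\|\zeta\|_{L^\infty}^{1/2}\le C$, by \eqref{zetabounds}. Thus $|w|\le C\lambda^{1/2}$, and particles move a distance at most $CN^{1/2}$. For large $N$ the difference $\rho=\zeta-\zeta_0$ is therefore supported in $D_{2N}$. It has mean zero and satisfies
$$\partial_t\rho+w\cdot\nabla\rho=-w\cdot\nabla\zeta_0,\qquad w=K_\gamma\zeta_0+K_\gamma\rho,\qquad \rho(0)=0 .$$
By \eqref{zetabounds} and Lemma \ref{bslemma},
$$\frac d{dt}\|\rho\|_{L^2}\le\frac CN\|w\|_{L^2(D_{2N})}\le\frac CN\|K_\gamma\zeta_0\|_{L^2}+C\|\rho\|_{L^2}.$$
Gronwall's inequality and \eqref{close} yield $\|\rho(t)\|_{L^2}\le CN^{-3/2}$. Using Lemma \ref{bslemma} and \eqref{close} once more,
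\begin{equation}\label{wbound}
\int_0^T\lambda\,\|w\|^2_{H^1(D_{2N})}\,dt\le\frac CN+\frac C{N^3}\int_0^T\lambda(N+\lambda)^2\,dt\le C .
\end{equation}

\emph{The index.} Write $h=\partial_tg+q$ with $q=w\cdot\nabla g$. The functions $g(t)$ and $\partial_tg(t)$ are supported in $D_N$ and bounded in $C^2$ independently of $N$. So \eqref{wbound} gives $\int\lambda\|\nabla q\|_{L^2}^2\,dt\le C$. Consequently
$$\iint|\nabla q|_\gamma^2\le C,\qquad\Big|\iint\zeta\{g,q\}\Big|\le C,\qquad\Big|\iint\rho\{g,\partial_tg\}\Big|\le CN^{-1/2}.$$
Inserting these in \eqref{modelindex}, and using \eqref{gain} and \eqref{close}, we get
$$J(g)\le2\iint|\nabla\partial_tg|_\gamma^2+\iint\zeta_0\{g,\partial_tg\}+C\le4C_0N-\Gamma N+C=-N+C .$$
This is negative once $N$ is fixed sufficiently large.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{yudthm} and Corollary \ref{injcor}}\label{mainsection}

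\begin{proof}[Proof of Theorem \ref{mainthm}]
Openness follows from \eqref{energy} and Lemma \ref{indexlemma}(a). The statements about conjugate points follow from the facts recalled in Section \ref{backgroundsection}, since a compactly supported variation vanishes before time $T$.

For density it suffices to treat $n=1$. Indeed, choose $n$ disjoint open subsets of $O$. The corresponding sets of initial data are open and dense for $\|\cdot\|_*$, so their intersection is too. The resulting $n$ variations are orthogonal for $I_U$.

Let $U_0\in\X$ and $\varepsilon>0$, and pick $p\in O$. After adding a small multiple of a field equal to $\sgrad(a_1a_2)$ near $p$, we may assume $(\gamma^U)'(0)\ne0$. We are free to decrease $T$, so we may assume that $\gamma^U$ is an arc on $[0,T]$. By the uniform bound on the speed, we may also assume that the particle $p$ stays in $O$ during $[0,T]$ for every initial velocity $V_0$ with $\|V_0-U_0\|_*\le1$. Choose the chart to be orthonormal at $p$, and rotate it so that $c=(\nu^U)'(0)$ is real and positive.

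Take the objects given by Proposition \ref{waveprop} for $T$ and $\varepsilon$. That statement is invariant under area-preserving linear changes of $b$, so we may assume $\gamma_0$ is the identity. By (a), the Beltrami coefficients of $\gamma_1$ and $\gamma_2$ then have the same modulus. After a rotation of $b$ they are complex conjugates with nonnegative real part. So $\gamma_*$ corresponds to a path $x+iy(t)$ in $\mathbb D$, where $x\ge0$ is constant and $y$ is a step function with $|y|$ constant.

Choose $C^1$ functions $x_j$ with
$$x_j(0)=0,\qquad x_j'(0)=c,\qquad x_j'>0,\qquad x_j\le x+1/j,$$
which converge to $x$ on $(0,T]$. Choose $C^1$ functions $y_j$, vanishing near $t=0$, with $|y_j|\le|y|$ and $y_j\to y$ almost everywhere. For large $j$ the paths $x_j+iy_j$ lie in a common compact subset of $\mathbb D$. They are arcs, since $x_j$ is strictly increasing with positive derivative.

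Theorem \ref{franksthm} provides $V_0^j\in\X$ with
$$\|V_0^j-U_0\|_*<1/j,\qquad\|\nu^{V^j}-(x_j+iy_j)\|_{C^0}<1/j .$$
The paths $\gamma^{V^j}$ satisfy the hypothesis of Proposition \ref{waveprop}(c). Fix $j>1/\varepsilon$ so large that its conclusion holds.

Now apply Lemma \ref{zoomlemma}(b) to $V_0^j$ and $\psi_0$. For suitable small $r$, the solution $\tilde V$ with initial value $\tilde V_0=V_0^j+W^r[\psi_0]$ has $I_{\tilde V}(g^r)<0$. The support of $g^r$ shrinks to the trajectory of $p$ under $V^j$, so it lies in $(0,T)\times O$. By \eqref{scaling} and Proposition \ref{waveprop}(b), we have $\|\tilde V_0-U_0\|_*\le C\varepsilon$ with $C$ independent of $\varepsilon$. This proves density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{yudthm}]
For $t_1<t_2$ and a nonempty open $O\subset\operatorname{int}M$, let $\mathcal C(t_1,t_2,O)$ be the set of $U_0\in\mathcal Y$ such that $I_U(g)<0$ for some $g\in C_c^\infty((t_1,t_2)\times O)$. It is open by Lemma \ref{indexlemma}(a).

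The set $\mathcal C(0,t_2-t_1,O)$ is dense, by Theorem \ref{mainthm} and the density of $\X$ in $\mathcal Y$. Its preimage under the homeomorphism $U_0\mapsto U(t_1)$ is $\mathcal C(t_1,t_2,O)$, which is therefore dense as well.

Intersect these sets over rational $t_1<t_2$ and over $O$ in a countable base. By Baire's theorem the result is a dense $G_\delta$. For its elements, every open subset of space-time supports a negative variation. Lemma \ref{indexlemma}(b) gives the shorter paths. Taking infinitely many disjoint open sets, Lemma \ref{indexlemma}(a) gives infinite Morse index.
\end{proof}

\begin{proof}[Proof of Corollary \ref{injcor}]
By Theorem \ref{mainthm} there is $V_0\in\X$ with $\|V_0\|_*<\varepsilon$ and a conjugate time $\tau<1$. Then $\tau V_0$ is a critical point of the exponential map. Misio{\l}ek~\cite{mis15} proved that on a closed surface this map is not injective in any $H^s$ neighborhood of a critical point. Since $s>2$, a small such neighborhood lies in the ball $\|\cdot\|_*<\varepsilon$.
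\end{proof}

\section{Proof of Theorem \ref{spherethm}}\label{spheresection}

\begin{proof}
For $f\in\R^3$ let $Y_f(x)=f\times x$ be the corresponding Killing field on $S^2$. We have $\langle Y_f,Y_{\tilde f}\rangle_{L^2}=m\,f\cdot\tilde f$ for a constant $m>0$. Choose axes so that the projection of $U_0$ is $\Omega Y_{e_3}$. Conservation of angular momentum gives
$$\langle U(t),Y_f\rangle_{L^2}=m\Omega\, e_3\cdot f\qquad\text{for all }t .$$

Use the variation field $Y_{f(t)}$, with $f\in C_c^\infty((0,T);\R^3)$. Then $\Xi_s(t)$ is a rotation, and $D\Xi_s^{-1}\partial_t\Xi_s$ is the Killing field with angular velocity
$$sf'-\tfrac12s^2\,f\times f'+O(s^3).$$
Since $D\Xi_s$ is an isometry, formula \eqref{action} gives
$$E''(0)=m\int_0^T|f'|^2-\Omega\,e_3\cdot(f\times f')\,dt .$$
Take $f=\phi(t)\big(\cos\frac{\Omega t}2,\sin\frac{\Omega t}2,0\big)$. The index becomes
$$m\int_0^T\phi'(t)^2-\tfrac14\Omega^2\phi(t)^2\,dt,$$
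which is negative for some $\phi\in C_c^\infty(0,T)$ whenever $T>2\pi/\Omega$. So there is a conjugate time before every such $T$. The conjugate times form a closed set, bounded away from zero by Proposition \ref{lowerprop}. Hence the first one is at most $2\pi/\Omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arnold} V.I. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.
\bibitem{benn} J. Benn, \emph{Conjugate points in $\mathcal D^s_\mu(S^2)$}, J. Geom. Phys. \textbf{170} (2021), 104369.
\bibitem{bmp} J. Benn, G. Misio{\l}ek, and S.C. Preston, \emph{The exponential map of the group of area-preserving diffeomorphisms of a surface with boundary}, Arch. Ration. Mech. Anal. \textbf{229} (2018), 1015--1035.
\bibitem{bl} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. \textbf{201} (2015), 97--157.
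\bibitem{brenier} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.
\bibitem{cmo} D. C\'ordoba, L. Mart\'inez-Zoroa, and W. O\.za\'nski, \emph{Instantaneous gap loss of Sobolev regularity for the 2D incompressible Euler equations}, Duke Math. J. \textbf{173} (2024), 1931--1971.
\bibitem{cc} A.D.D. Craik and W.O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier-Stokes equations}, Proc. Roy. Soc. London A \textbf{406} (1986), 13--26.
\bibitem{dhm} T. Drivas, P. Heslin, and G. Misio{\l}ek, \emph{Distance geometry and a hydrodynamical Hopf-Rinow criterion}, arXiv:2610.03926.
\bibitem{dmsy} T. Drivas, G. Misio{\l}ek, B. Shi, and T. Yoneda, \emph{Conjugate and cut points in ideal fluid motion}, Ann. Math. Qu\'e. \textbf{46} (2022), 207--225.
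\bibitem{em} D. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.
\bibitem{emp} D. Ebin, G. Misio{\l}ek, and S.C. Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. \textbf{16} (2006), 850--868.
\bibitem{ekeland} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.
\bibitem{ej} T. Elgindi and I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE \textbf{3} (2017), article 7.
\bibitem{elmas} T. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. \textbf{235} (2020), 1979--2025.
\bibitem{franks} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{158} (1971), 301--308.
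\bibitem{gh} O. Glass and T. Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. \textbf{93} (2010), 61--90.
\bibitem{ks} A. Kiselev and V. \v{S}ver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014), 1205--1220.
\bibitem{llp} A. Le Brigant, L. Lichtenfelz, and S.C. Preston, \emph{Conjugate points on Lie groups with left-invariant metrics}, arXiv:2408.03854.
\bibitem{lp} A. Le Brigant and S.C. Preston, \emph{Conjugate points along Kolmogorov flows on the torus}, arXiv:2304.05674.
\bibitem{mis93} G. Misio{\l}ek, \emph{Stability of flows of ideal fluids and the geometry of the group of diffeomorphisms}, Indiana Univ. Math. J. \textbf{42} (1993), 215--235.
\bibitem{mis96} G. Misio{\l}ek, \emph{Conjugate points in $\mathcal D_\mu(\mathbb T^2)$}, Proc. Amer. Math. Soc. \textbf{124} (1996), 977--982.
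\bibitem{mis15} G. Misio{\l}ek, \emph{The exponential map near conjugate points in 2D hydrodynamics}, Arnold Math. J. \textbf{1} (2015), 243--251.
\bibitem{mp} G. Misio{\l}ek and S.C. Preston, \emph{Fredholm properties of Riemannian exponential maps on diffeomorphism groups}, Invent. Math. \textbf{179} (2010), 191--227.
\bibitem{hardest} S.C. Preston, \emph{On the volumorphism group, the first conjugate point is always the hardest}, Commun. Math. Phys. \textbf{267} (2006), 493--513.
\bibitem{preston} S.C. Preston, \emph{Conjugate point criteria on the area-preserving diffeomorphism group}, J. Geom. Phys. \textbf{183} (2023), 104680; arXiv:2206.09537.
\bibitem{rudin} W. Rudin, \emph{Real and Complex Analysis}, third edition, McGraw-Hill, New York, 1987.
\bibitem{suri} A. Suri, \emph{Conjugate points along spherical harmonics}, arXiv:2402.10578.
\bibitem{ty} T. Tauchi and T. Yoneda, \emph{Existence of a conjugate point in the incompressible Euler flow on an ellipsoid}, arXiv:1907.08365.
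\bibitem{taylor} M.E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, second edition, Springer, New York, 2011.
\bibitem{yudovich} V.I. Yudovich, \emph{Non-stationary flow of an ideal incompressible liquid}, USSR Comp. Math. \& Math. Phys. \textbf{3} (1963), 1407--1456.

\end{thebibliography}
\end{document}
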